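\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Isolated singularities which force general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract :}

In every dimension $n\geq 2$, we construct an isolated hypersurface singularity which occurs only on varieties of general type. This confirms an expectation of Bogomolov, Cascini and de Oliveira. The singularity can even be chosen to force an arbitrarily large canonical volume.

\medskip
\noindent{\small Keywords : Isolated singularity, variety of general type, volume.\\
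AMS Classification : 14B05, 14E30, 14J17.}

\section*{Introduction}

A germ of complex analytic space is said to {\it occur} on an algebraic variety $X$ if it is isomorphic to the germ of $X$ at one of its points. Every isolated singularity occurs on some projective variety (see \cite{Art}), and one may ask how far it restricts the birational class of this variety. The question goes back to Enriques, who asked whether every surface singularity occurs on a rational surface. Ciliberto and Greco \cite{CG} showed that the answer is negative. By comparing numbers of parameters they found, for a given algebraic family of surfaces, singularities which occur on no surface birational to a member of this family. Later, Bogomolov, Cascini and de Oliveira \cite{BCO} proved that every isolated singularity occurs on a simply connected projective variety which is smooth elsewhere. Their varieties are of general type, and they expected that for some singularities this cannot be avoided (see the introduction of \cite{BCO}). Excluding one family at a time does not decide the matter, since the varieties which are not of general type are birationally unbounded.

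The {\it volume} $\vol(X)$ of a variety $X$ is the volume of the canonical divisor of any smooth projective variety birational to $X$. It is positive exactly when $X$ is of {\it general type}. Our main result confirms the above expectation in all dimensions.

\begin{theo}
\label{theomain}
For every integer $n\geq 2$ and every real number $v\geq 0$, there exists an $n$-dimensional isolated hypersurface singularity, defined over $\Q$, such that every algebraic variety on which it occurs is of general type and has volume greater than $v$.
\end{theo}

Nothing is assumed about the other singularities of the variety. In particular, such a singularity occurs on no rational, uniruled or Calabi--Yau variety. Its equation is given in \S\ref{subsectionisolated}. It depends on one large integer, for which the proof gives no effective bound.

The theorem follows from a statement about disjoint divisors of general type. It is known that sufficiently many disjoint divisors on a given projective manifold lie in fibers of a map onto a curve, the number required depending on the Picard number (see \cite{Tot}, \cite{BPS}). We have no control on the Picard number, and use instead the volume and the normal bundles of the divisors. The passage from a bound on a volume to a birational model of bounded degree is the method of Hacon, McKernan and Xu \cite{HMX1}, \cite{HMX2}.

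Section 1 contains the estimates on volumes and some facts about ordinary multiple points. In section 2, we state the results on divisors and on ordinary points, and deduce theorem \ref{theomain}. These results are proved in section 3.

\section{Disjoint divisors and ordinary points}

\subsection{Volumes and minimal models}

Varieties are irreducible and defined over $\C$, and $n\geq 2$ throughout. The volume of a divisor $L$ on an $n$-dimensional projective variety is
$$\vol(L)=\limsup_{k\to\infty}\frac{n!\,h^0(kL)}{k^n}.$$
It extends to a continuous function on numerical classes, homogeneous of degree $n$. It does not decrease when an effective divisor is added to $L$, and it equals $L^n$ when $L$ is nef (see \cite{Laz}, \S 2.2). We will use the two following theorems.

\begin{theo}[\cite{BCHM}]
\label{theommp}
Let $Y$ be a smooth projective variety of dimension $n$, let $B$ be a sum of disjoint smooth prime divisors and let $A$ be an ample $\Q$-divisor. After replacing $A$ by a $\Q$-linearly equivalent effective divisor, there is a birational map $Y\dashrightarrow Y'$ onto a normal $\Q$-factorial projective variety, whose inverse contracts no divisor, with the following properties. Denote push-forwards to $Y'$ by a prime and put $P=K_{Y'}+B'+A'$.

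1. Every contracted divisor is uniruled. The components of $B'$ are normal and pairwise disjoint.

2. If $K_Y+B+A$ is pseudo-effective, then $P$ is nef and $P^n=\vol(K_Y+B+A)$.

3. Otherwise, there is a fibration $Y'\to V$ of relative Picard number one, with $\dim V<n$, for which $-P$ is relatively ample.
\end{theo}

Indeed, for $A$ general with small coefficients, the pair $(Y,B+A)$ is purely log terminal and $B+A$ is $\Q$-linearly equivalent to a big klt boundary. So the minimal model program with scaling terminates (\cite{BCHM}, corollaries 1.3.3 and 1.4.2). It contracts only uniruled divisors by \cite{Kaw}. The pair stays purely log terminal, which gives the assertion on $B'$ (\cite{KM}, corollaries 3.42 to 3.44 and proposition 5.51).

\begin{theo}[\cite{HMX2}, theorem 1.3]
\label{theohmx}
There is an integer $m\geq1$, depending only on $n$, with the following property. If $Y$ is a smooth projective variety of dimension at most $n$ and $B$ is a possibly empty sum of disjoint smooth prime divisors such that $K_Y+B$ is big, then $|m(K_Y+B)|$ maps $Y$ birationally onto its image.
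\end{theo}

This integer $m$ is fixed from now on. When a linear system $|L|$ is birational, the degree of the image is at most $\vol(L)$. In particular, every variety $D$ of general type and dimension $n-1$ satisfies
\begin{equation}
\label{eqminvol}
\vol(D)\geq m^{1-n}.
\end{equation}

\subsection{Disjoint divisors of general type}

In this paragraph, $Y$ is a smooth projective variety of dimension $n$ and $D_1,\dots,D_r$ are pairwise disjoint smooth prime divisors of $Y$, each of general type.

\begin{lemma}
\label{lemmapsef}
The divisor $K_Y+D_1+D_2$ is pseudo-effective.
\end{lemma}

\noindent{\bf Proof :}

Otherwise $K_Y+D_1+D_2+A$ is not pseudo-effective for some ample $\Q$-divisor $A$, and theorem \ref{theommp} gives a fibration $Y'\to V$. The divisors $D_1$ and $D_2$ are not uniruled, so $D'_1$ and $D'_2$ are non-zero. They are disjoint.

The general fiber $F$ is covered by rational curves. By specialization, every point of $Y'$ lies on a rational curve contained in a fiber. Since the relative Picard number is one, $D'_i$ is either relatively ample or numerically trivial over $V$. In the second case it would contain all those rational curves which meet it, and so it would be uniruled. Thus $D'_1$ and $D'_2$ cut two disjoint ample divisors on $F$. This forces $F$ to be a curve, hence a projective line in the smooth locus of $Y'$. Then $P\cdot F\geq -2+1+1=0$, whereas $-P$ is relatively ample. $\square$

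\begin{lemma}
\label{lemmalower}
If $r\geq3$, then $\vol(K_Y+D_1+\dots+D_r)\geq \vol(D_3)+\dots+\vol(D_r)$.
\end{lemma}

\noindent{\bf Proof :}

Put $B=D_1+\dots+D_r$ and let $A$ be an ample $\Q$-divisor. By lemma \ref{lemmapsef}, we are in case 2 of theorem \ref{theommp}, and no $D_j$ is contracted. The same lemma shows that $K_Y+D_1+D_2+A$ is big, so its push-forward is $\Q$-linearly equivalent to an effective divisor. As $P$ is nef, we get
$$\vol(K_Y+B+A)=P^n\geq\sum_{j\geq3}P^{n-1}\cdot D'_j=\sum_{j\geq3}\vol(P|_{D'_j}).$$
By adjunction (\cite{Kol}, \S 4.1), the restriction of $P$ to the normal variety $D'_j$ is the sum of $K_{D'_j}$ and an effective $\Q$-divisor. The pluricanonical forms of $D_j$ are regular on the smooth locus of $D'_j$, so $\vol(P|_{D'_j})\geq\vol(D_j)$. It remains to let $A$ tend to zero. $\square$

\subsection{Bounded divisors}

Let $e$ be a positive integer. A smooth prime divisor $D$ of a smooth projective variety $Y$ is called {\it $e$-bounded} if it has an embedding in $\PP^e$ of degree at most $e$ whose hyperplane class $H$ satisfies the two following conditions.

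- For every $k\geq1$, every section of $kH$ is the restriction of a form of degree $k$.

- The classes $H-K_D$ and $H-K_Y|_D$ have non-zero sections.

\noindent The condition on $H-K_Y|_D$ prevents the normal bundle of $D$ from being too negative. Note that the geometric genus satisfies $p_g(D)\leq h^0(H)\leq e+1$.

\begin{lemma}
\label{lemmaupper}
If $\dim Y=n$ and $D_1,\dots,D_r$ are pairwise disjoint $e$-bounded divisors, then
$$\vol(K_Y+D_1+\dots+D_r)\leq\vol(Y)+rne.$$
\end{lemma}

\noindent{\bf Proof :}

Pass from $kK_Y$ to $k(K_Y+D_1+\dots+D_r)$ in $rk$ steps, adding one of the $D_j$ at each step. A step increases $h^0$ by at most
$$h^0\big(D_j,\,iK_{D_j}+(k-i)K_Y|_{D_j}\big)$$
for some $1\leq i\leq k$. This is at most $h^0(D_j,kH)\leq ek^{n-1}/(n-1)!+O(k^{n-2})$, which gives the inequality. $\square$

\subsection{Ordinary points}

A point $x$ of an $n$-dimensional variety $X$ is an {\it ordinary point of multiplicity $d$} if $(X,x)$ is a hypersurface singularity whose projectivized tangent cone is a smooth hypersurface $D\subset\PP^n$ of degree $d$. We simply call $D$ the tangent cone. We denote by ${\cal H}_d$ the variety of smooth hypersurfaces of degree $d$ in $\PP^n$.

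\begin{lemma}
\label{lemmaord}
Let $X$ be a projective variety of dimension $n$ with distinct ordinary points $x_1,\dots,x_r$, of multiplicities between $n+2$ and $d$. Then their tangent cones are pairwise disjoint $d^n$-bounded divisors of general type on a resolution $Y$ of $X$.
\end{lemma}

\noindent{\bf Proof :}

Blow up these points. The result is smooth along the exceptional divisors, which are the tangent cones $D_j$, with normal bundle ${\cal O}(-1)$. Resolve the remaining singularities without touching the smooth locus. If $D_j$ has degree $d_j$, then $K_{D_j}={\cal O}(d_j-n-1)$ is ample and $K_Y|_{D_j}={\cal O}(d_j-n)$. So the embedding of $D_j$ by the monomials of degree $d_j-n$ has the required properties. $\square$

\medskip
Ordinary points of one given multiplicity are easy to create in large numbers.

\begin{prop}
\label{propelem}
Let $d\geq2$ and $D_1,\dots,D_r\in{\cal H}_d$. There is a projective variety $X$ with $r$ ordinary points of tangent cones $D_1,\dots,D_r$, which is birational to a family of hypersurfaces of degree $d$ over a line. It can be chosen not of general type if $d\leq n+1$, or if all the $D_j$ are equal.
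\end{prop}

\noindent{\bf Proof :}

By interpolation, there is a form $F(y_0,\dots,y_n;t)$ of degree $d$ in $y$, with coefficients in $\C[t]$, which defines $D_j$ for $t=j$. Put $u(t)=(t-1)\cdots(t-r)$ and consider the hypersurface
$$F(u(t),y_1,\dots,y_n;t)=0$$
of $\C^{n+1}$. At the point $(t,y)=(j,0)$, the functions $u,y_1,\dots,y_n$ are local coordinates, so this point is ordinary with tangent cone $D_j$. These $r$ points lie on the unique component which dominates the $t$-line. Let $X$ be its projective closure.

The substitution $y_i=u(t)x_i$ is an elementary transformation of the trivial $\PP^n$-bundle along hyperplanes of $r$ fibers (compare \cite{Wel}, \S 1.3). It shows that $X$ is birational to the family $F(1,x_1,\dots,x_n;t)=0$. If $d\leq n+1$, the general fiber is not of general type, so neither is $X$. If the $D_j$ are equal, take $F$ independent of $t$. Then $X$ is birational to $D_1\times\PP^1$. $\square$

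\section{Statements of the results}

\subsection{Divisors and ordinary points on varieties of bounded volume}

\begin{theo}
\label{theodiv}
Given $n$, $e$ and $v\geq0$, there is an integer $N$ with the following property. Let $Y$ be a smooth projective variety of dimension $n$ with $\vol(Y)\leq v$. In any finite collection of pairwise disjoint $e$-bounded divisors of general type on $Y$, all but at most $N$ have the same geometric genus.
\end{theo}

The case $v=0$ covers all the varieties which are not of general type.

\begin{cor}
\label{cortwo}
Given $n$, $v\geq0$ and $d'>d\geq n+2$, there is an integer $N$ such that every projective variety of dimension $n$ having $N$ ordinary points of multiplicity $d$ and $N$ ordinary points of multiplicity $d'$ has volume greater than $v$.
\end{cor}

\noindent{\bf Proof :}

The two kinds of tangent cones have different geometric genera, namely $\binom{d-1}{n}$ and $\binom{d'-1}{n}$. Apply lemma \ref{lemmaord} and theorem \ref{theodiv}. $\square$

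\medskip
One multiplicity is enough when the tangent cones are general.

\begin{theo}
\label{theogen}
Given $n$, $v\geq0$ and $d\geq n+2$, there are an integer $N$ and a dense Zariski open subset $\Omega\subset{\cal H}_d^N$ with the following property. Every projective variety of dimension $n$ having $N$ ordinary points with tangent cones $(D_1,\dots,D_N)\in\Omega$ has volume greater than $v$.
\end{theo}

\begin{rem}
By proposition \ref{propelem}, theorem \ref{theogen} fails for every $2\leq d\leq n+1$, and one cannot take $\Omega={\cal H}_d^N$. The same proposition shows that corollary \ref{cortwo} needs $d\neq d'$. The bound on the normal bundles in theorem \ref{theodiv} is also necessary: any number of general plane quartics and quintics become disjoint on a rational surface once their intersection points are blown up.
\end{rem}

\subsection{Isolated singularities}
\label{subsectionisolated}

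We now construct one singularity whose blow-up contains all the points required by corollary \ref{cortwo}.

\medskip
\noindent{\bf Proof of theorem \ref{theomain} :}

Let $N$ be given by corollary \ref{cortwo} for $d=n+2$ and $d'=n+3$. Put $d_j=n+2$ for $1\leq j\leq N$ and $d_j=n+3$ for $N<j\leq2N$. Let $\mathfrak m_j\subset\Q[y_0,\dots,y_n]$ be the ideal of the point $q_j=(0,j,0,\dots,0)$. By the Chinese remainder theorem, there is a polynomial $g$ with rational coefficients such that
$$g\equiv y_0^{d_j}+(y_1-j)^{d_j}+y_2^{d_j}+\dots+y_n^{d_j}\pmod{\mathfrak m_j^{d_j+1}}\qquad(1\leq j\leq2N).$$
Its degree $\ell$ is at least $n+3$, and it is not divisible by $y_0$. Set
$$f=x_0^\ell\,g\Big(x_0,\frac{x_1}{x_0},\dots,\frac{x_n}{x_0}\Big)+x_0^{2\ell+1}+\dots+x_n^{2\ell+1}.$$
The first term is a polynomial whose monomials have degrees between $\ell$ and $2\ell$. So the top degree form of $f$ is the Fermat form, and $f$ has finitely many critical points. Thus $\{f=0\}$ has an isolated singularity at the origin.

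In the chart $x_0=y_0$, $x_i=y_0y_i$, the blow-up of this hypersurface at the origin has equation
$$g(y)+y_0^{\ell+1}\big(1+y_1^{2\ell+1}+\dots+y_n^{2\ell+1}\big)=0.$$
Since $\ell+1>d_j$, it has an ordinary point of multiplicity $d_j$ at each $q_j$.

Assume that this singularity occurs at a point $x$ of a variety $X$. Replacing $X$ by a projective closure of an affine neighbourhood of $x$, we may suppose that $X$ is projective. Blowing up a point commutes with analytic isomorphisms. Hence the blow-up of $X$ at $x$ has $N$ ordinary points of multiplicity $n+2$ and $N$ of multiplicity $n+3$. By corollary \ref{cortwo}, $\vol(X)>v$. $\square$

\begin{rem}
For surfaces, the conclusion depends only on the resolution graph. Indeed, a smooth curve of genus $\gamma\geq2$ and self-intersection at least $-s$, where $s\geq0$, is $(3\gamma+s)$-bounded: take for $H$ any class of degree $3\gamma+s$. For $n=2$, the singularity above has a resolution containing $2N$ disjoint curves, $N$ of genus $3$ and self-intersection $-4$, and $N$ of genus $6$ and self-intersection $-5$. So for $N$ large, theorem \ref{theodiv} applies to every normal singularity with the same weighted resolution graph.
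\end{rem}

\begin{rem}
In contrast, the product of this singularity with a smooth curve occurs on a rational variety. This follows from a classical change of variables due to Tougeron. Put $h=\partial f/\partial x_0$. Taylor's formula gives
$$f(x_0+zh,x_1,\dots,x_n)=f+h^2\big(z+z^2R(x,z)\big)$$
for some polynomial $R$. Taking $w=-z-z^2R$ as a new local coordinate, we see that the hypersurface $\{f=wh^2\}$ of $\C^{n+2}$ is isomorphic near the origin to $\{f=0\}\times\C$. This hypersurface is rational, as its equation can be solved for $w$.
\end{rem}

\section{Proof of theorems \ref{theodiv} and \ref{theogen}}

The numbers $n$, $e$ and $v$ are fixed in this section. The varieties $Y$ under consideration do not form a bounded family. We first extract from them some data which do, and which retain a trace of the disjointness of the divisors. Then we let the number of divisors go to infinity.

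\subsection{Reduction to a bounded family}

Let $b$ be a positive integer. A {\it patch} of complexity at most $b$ consists of

- an irreducible hypersurface $W\subset\PP^{n+1}$ and an irreducible subvariety $Z\subset W$ of dimension $n-1$,

- a smooth irreducible subvariety $D\subset\PP^e$ of dimension $n-1$,

- forms $\sigma,s_0,\dots,s_{n+1}$ on $\PP^e$, where the $s_i$ have the same degree.

\noindent All these varieties and forms are required to have degree at most $b$. Moreover, the open set $D^\circ=D\cap\{\sigma\neq0\}$ must be non-empty, and $(s_0:\dots:s_{n+1})$ must be defined everywhere on $D^\circ$ and map it injectively into $Z$. We denote the image by $Z^\circ$. Note that $D$ is birational to $Z$.

Two patches are called {\it compatible} if they have the same hypersurface $W$ and if their subvarieties $Z_1$ and $Z_2$ satisfy
$$Z_1^\circ\cap Z_2=Z_1\cap Z_2^\circ=\emptyset.$$
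In particular, $Z_1\neq Z_2$.

Subvarieties of bounded degree of a given projective space have finitely many Hilbert polynomials. So by Chevalley's theorem, the patches of complexity at most $b$ form a constructible subset $\cal P$ of a scheme of finite type, namely a finite union of products of Hilbert schemes and spaces of forms. For the same reason, the compatible pairs form a constructible subset of ${\cal P}\times{\cal P}$. The function $p_g(D)$ is locally constant on $\cal P$, since the varieties $D$ vary in smooth projective families.

\begin{prop}
\label{proppatch}
There are integers $b$ and $c$, depending only on $n$, $e$ and $v$, with the following property. Let $Y$ be a smooth projective variety of dimension $n$ with $\vol(Y)\leq v$, and let $D_1,\dots,D_r$ be pairwise disjoint $e$-bounded divisors of general type. After discarding at most $c$ of them, the embedded varieties $D_j\subset\PP^e$ can be completed to pairwise compatible patches of complexity at most $b$.
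\end{prop}

\noindent{\bf Proof :}

We may assume that $r\geq3$. Put $L=K_Y+D_1+D_2+D_3$ and $w=v+3ne$. By lemmas \ref{lemmalower} and \ref{lemmaupper},
$$0<\vol(L)\leq w.$$
By theorem \ref{theohmx}, the system $|mL|$ is birational. Taking general linear combinations of its sections, we find $s_0,\dots,s_{n+1}\in H^0(Y,mL)$ such that $\varphi=(s_0:\dots:s_{n+1})$ maps $Y$ birationally onto a hypersurface $W$ of degree $\delta\leq m^nw$, and such that $(s_0:\dots:s_n)$ is dominant onto $\PP^n$.

Let $G(z_0,\dots,z_{n+1})$ be an irreducible equation of $W$. It involves $z_{n+1}$, so $\partial G/\partial z_{n+1}$ does not vanish identically on $W$. The Jacobian
$$J=\sum_{i=0}^n(-1)^is_i\,ds_0\wedge\dots\wedge\widehat{ds_i}\wedge\dots\wedge ds_n$$
is a non-zero section of $K_Y+(n+1)mL$. Let $\theta$ be a section with divisor $D_1+D_2+D_3$, and put
$$\sigma=\theta\cdot J\cdot\frac{\partial G}{\partial z_{n+1}}(s_0,\dots,s_{n+1}).$$
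This is a non-zero section of $aL$, where $a=1+m(n+\delta)$ is bounded in terms of $n$, $e$ and $v$.

Let $U=\{\sigma\neq0\}\subset Y$. Since $J$ does not vanish on $U$, the sections $s_0,\dots,s_n$ have no common zero there and define an \'etale map $U\to\PP^n$. By the choice of the last factor of $\sigma$, the hypersurface $W$ is smooth and \'etale over $\PP^n$ along $\varphi(U)$. So $\varphi:U\to W$ is \'etale and birational. It is therefore an open immersion.

Let $I$ be the set of indices $j\geq4$ for which $\sigma$ vanishes identically on $D_j$. The class $aL-\sum_{j\in I}D_j$ is effective. Using lemma \ref{lemmalower} and (\ref{eqminvol}), we obtain
$$(a+1)^nw\geq\vol\big((a+1)L\big)\geq\vol\Big(L+\sum_{j\in I}D_j\Big)\geq m^{1-n}\,\#I.$$
Thus $\#I$ is bounded. We discard $D_1$, $D_2$, $D_3$ and the $D_j$ with $j\in I$.

Let $D_j$ be one of the remaining divisors. It is disjoint from $D_1$, $D_2$ and $D_3$, so $L|_{D_j}=K_Y|_{D_j}$. Choose a non-zero section $\tau$ of $H-K_Y|_{D_j}$. The sections $\tau^a\sigma$ and $\tau^ms_i$ on $D_j$ are restrictions of forms of degrees $a$ and $m$ on $\PP^e$. The first one defines a non-empty open set $D_j^\circ\subset D_j\cap U$, on which the others define the injective map $\varphi$. The closure $Z_j$ of the image has degree at most $m^{n-1}e$. This gives a patch of bounded complexity.

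Finally, $\varphi(D_j\cap U)$ is closed in the open subset $\varphi(U)$ of $W$. Hence $Z_j\cap\varphi(U)=\varphi(D_j\cap U)$. For $i\neq j$, this set is disjoint from $\varphi(D_i\cap U)$, which contains $Z_i^\circ$. So the patches are pairwise compatible. $\square$

\medskip
From now on, $\cal P$ denotes the set of patches for this value of $b$.

\subsection{Infinite sequences of patches}

\begin{lemma}
\label{lemmacompact}
Let ${\cal P}_1,{\cal P}_2,\dots$ be constructible subsets of $\cal P$. Assume that for every $r$ there are pairwise compatible patches $p_1\in{\cal P}_1,\dots,p_r\in{\cal P}_r$. Then there is an infinite sequence of pairwise compatible patches $p_j\in{\cal P}_j$.
\end{lemma}

\noindent{\bf Proof :}

This is the usual compactness argument. Over $\C$, a decreasing sequence of non-empty constructible sets has non-empty intersection. Indeed, their closures stabilize, so they all contain a dense open subset of one fixed irreducible variety, and a very general point of this variety lies in all of them.

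Call a finite sequence extendable if it is the beginning of arbitrarily long sequences as in the hypothesis. The empty sequence is extendable. Let $(p_1,\dots,p_j)$ be extendable. For $r>j$, the patches $p_{j+1}$ which appear in one of its extensions of length $r$ form a non-empty constructible set, and these sets decrease with $r$. Any $p_{j+1}$ in their intersection makes $(p_1,\dots,p_{j+1})$ extendable. We conclude by induction. $\square$

\medskip
Let $(p_j)$ be an infinite sequence of pairwise compatible patches, with common hypersurface $W$. A {\it limit family} of this sequence is an irreducible locally closed subvariety $T\subset\cal P$ of positive dimension in which the terms of the sequence are Zariski dense. A dense open subset of a limit family is again a limit family.

Since the $p_j$ are distinct, the closure of any infinite subsequence has a component of positive dimension. The terms of the subsequence are dense in this component, and as $\cal P$ is constructible, a dense open subset of it is a limit family.

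All the patches $t\in T$ have hypersurface $W$. We write $D_t$, $Z_t$ and $Z_t^\circ$ for their other data. The next proposition says that the divisors $Z_t$ of all the limit families behave like the members of a single pencil.

\begin{prop}
\label{proppencil}
Let $T$ and $T'$ be limit families of the same sequence.

1. There are $t\in T$ and $t'\in T'$ such that $Z_t=Z_{t'}$.

2. There is a locally closed subvariety of codimension one in $T$ on which $Z_t$ is constant.
\end{prop}

\noindent{\bf Proof :}

The pairs $(p_i,p_j)$ with $i\neq j$ are dense in $T\times T'$. Since compatibility is a constructible condition, it holds on a dense open subset $O\subset T\times T'$.

The variety ${\cal Z}=\{(t,x)\in T\times W\mid x\in Z_t\}$ is proper over $T$, with irreducible fibers of dimension $n-1$. So it is irreducible of dimension $\dim T+n-1$. It dominates $W$, because infinitely many of the divisors $Z_t$ are distinct. The condition $x\in Z_t^\circ$ defines a dense constructible subset of $\cal Z$. By generic smoothness, this subset contains a dense open subset ${\cal Z}^\circ$ of $\cal Z$ which is smooth over $W$, of relative dimension $\dim T-1$. Define ${\cal Z}'^\circ$ from $T'$ in the same way. The fiber product
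$${\cal V}={\cal Z}^\circ\times_W{\cal Z}'^\circ$$
is non-empty and has pure dimension $\dim T+\dim T'+n-2$.

If $(t,t',x)\in\cal V$, then $x\in Z_t^\circ\cap Z_{t'}$, so $t$ and $t'$ are not compatible. The image of $\cal V$ in $T\times T'$ thus avoids $O$, and has dimension at most $\dim T+\dim T'-1$. It follows that every non-empty fiber of ${\cal V}\to T\times T'$ has dimension at least $n-1$. But the fiber over $(t,t')$ is contained in $Z_t\cap Z_{t'}$, and these two varieties are irreducible of dimension $n-1$. Hence
$$Z_t=Z_{t'}\quad\text{for every }(t,t',x)\in{\cal V}.$$
This proves the first part.

For the second part, take $T'=T$ and ${\cal Z}'^\circ={\cal Z}^\circ$, and choose $x$ in the image of ${\cal Z}^\circ\to W$. The set $\{t\mid(t,x)\in{\cal Z}^\circ\}$ has dimension $\dim T-1$, and $Z_t$ is constant on it by the equality above. $\square$

\subsection{End of the proofs}

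\noindent{\bf Proof of theorem \ref{theodiv} :}

Assume that no integer $N$ is suitable. The geometric genus of an $e$-bounded divisor takes at most $e+2$ values. So there are two integers $\gamma\neq\gamma'$ with the following property: for every $r$, some $Y$ with $\vol(Y)\leq v$ contains $2r$ pairwise disjoint $e$-bounded divisors of general type, $r$ of geometric genus $\gamma$ and $r$ of geometric genus $\gamma'$.

Let ${\cal P}_j$ be the set of patches with $p_g(D)=\gamma$ if $j$ is odd, and the set of patches with $p_g(D)=\gamma'$ if $j$ is even. By proposition \ref{proppatch} and lemma \ref{lemmacompact}, there is an infinite sequence of pairwise compatible patches $p_j\in{\cal P}_j$. Let $T$ be a limit family obtained from its odd terms and $T'$ one obtained from its even terms. Then $p_g(D_t)=\gamma$ for all $t\in T$ and $p_g(D_{t'})=\gamma'$ for all $t'\in T'$. By the first part of proposition \ref{proppencil}, some $D_t$ is birational to some $D_{t'}$. This is impossible, since the geometric genus is a birational invariant. $\square$

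\medskip
\noindent{\bf Proof of theorem \ref{theogen} :}

Take $e=d^n$ and embed the members of ${\cal H}_d$ in $\PP^e$ by the monomials of degree $d-n$, as in lemma \ref{lemmaord}. Let $A_N\subset{\cal H}_d^N$ be the set of $N$-tuples of tangent cones which are realized on some projective variety of volume at most $v$. Assume that $A_N$ is Zariski dense for every $N$.

Let $B_r\subset{\cal H}_d^r$ be the constructible set of $r$-tuples which can be completed to pairwise compatible patches. By lemma \ref{lemmaord} and proposition \ref{proppatch}, the set $A_{r+c}$ is contained in the union of the inverse images of $B_r$ under the coordinate projections. So $B_r$ is dense and contains a dense open subset.

Choose a countable subfield of $\C$ over which all these open subsets are defined. Choose hypersurfaces $D_1,D_2,\dots$ whose coefficients, taken together, are algebraically independent over this field. Then $(D_1,\dots,D_r)\in B_r$ for all $r$. Moreover, every infinite set of these hypersurfaces is Zariski dense in ${\cal H}_d$. Indeed, a proper closed subset is defined over a field of finite transcendence degree, so it contains only finitely many of the $D_j$.

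By lemma \ref{lemmacompact}, the $D_j$ can all be completed to pairwise compatible patches. Let $T$ be a limit family of this sequence. After shrinking $T$, each $D_t$ is a member of ${\cal H}_d$ and $t\mapsto D_t$ is a smooth dominant morphism $T\to{\cal H}_d$.

Two birational members of ${\cal H}_d$ are isomorphic, because their canonical bundles are ample. Also, ${\cal O}(1)$ is one of the finitely many roots of order $d-n-1$ of the canonical bundle. So a birational class in ${\cal H}_d$ is a finite union of orbits of $\mathrm{PGL}_{n+1}$. Its codimension is at least
$$\binom{n+d}{n}-(n+1)^2\geq\binom{2n+2}{2}-(n+1)^2=n(n+1)\geq2.$$
The inverse image of a birational class in $T$ therefore has codimension at least two. This contradicts the second part of proposition \ref{proppencil}. Hence some $A_N$ is not dense, and we take for $\Omega$ the complement of its closure. $\square$

\end{document}
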